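\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{obs}[thm]{Observation}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\C}{\mathcal{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\tow}{\mathrm{tow}}
\newcommand{\atp}{\mathrm{atp}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\br}{\mathrm{br}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\FPT}{\mathrm{FPT}}
\newcommand{\AW}{\mathrm{AW}[*]}

\title{A Dichotomy for Elementary First Order Model Checking}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A First Order (FO) sentence can be decided on a tree in linear time, but under standard assumptions the dependence on the sentence must be a tower of exponentials of unbounded height. Lampis showed that the dependence becomes elementary on graphs of bounded pathwidth, and Gajarsk\'y et al.\ extended this to an almost complete classification of subgraph-closed classes.

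We classify all hereditary graph classes. Under the almost-everywhere form of the Exponential Time Hypothesis, elementary dependence is possible exactly when the class has elementarily many FO types of each quantifier rank or, equivalently, when short formulas cannot define huge trees of some fixed height. This settles a conjecture of Pilipczuk and Toru\'nczyk, whose hardness half holds as stated and whose algorithmic half needs a quantitative correction. We also prove two structural conjectures unconditionally: the quantifier alternation hierarchy collapses on a hereditary class exactly when the class has bounded rank, and such classes are exactly the transductions of classes of bounded tree rank. All but the last result extend to colored structures over any finite relational signature.
\end{abstract}

\section{Introduction}

An algorithmic meta-theorem solves at once every problem that can be written in some logic, provided that the input comes from a suitable class. The model example is Courcelle's theorem \cite{Cou}. For First Order (FO) logic we now know how far such theorems go. Assuming $\FPT\neq\AW$, a sentence $\phi$ can be decided on a hereditary graph class in time $f(|\phi|)n^{O(1)}$ if and only if the class is monadically dependent \cite{DMT24,DMT26}.

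This classification says nothing about $f$, which is usually enormous. Frick and Grohe \cite{FG} showed, under the same assumption, that already for trees $f$ cannot be \emph{elementary}, that is, bounded by a tower of exponentials of fixed height. Elementary dependence is possible for bounded degree \cite{FG}, for bounded tree-depth \cite{GH}, and, by a theorem of Lampis \cite{Lam}, for bounded pathwidth. One would like to know what separates these classes from trees.

Gajarsk\'y, Pilipczuk, Soko{\l}owski, Stamoulis and Toru\'nczyk \cite{GPSST} came close to an answer for subgraph-closed classes. Their parameter, \emph{tree rank}, measures the height of the highly branching trees that occur as shallow topological minors. Their lower bound applies if tree rank is unbounded, and their algorithm applies if it is bounded and the excluded trees have elementary size. The classes in between were left open.

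For dense classes, shallow minors are replaced by logical definitions. A class has \emph{bounded rank} if, for some $d$, no FO formula defines all trees of height $d$ in colorings of its members. Three conjectures describe the expected picture for a hereditary graph class $\C$.
\begin{enumerate}
\item[(A)] $\C$ has elementary model checking if and only if it has bounded rank. This is due to Pilipczuk and Toru\'nczyk \cite[Conjecture XI.24]{Tor}. The authors of \cite{GPSST} suspected that a quantitative version of rank would be needed.
\item[(B)] The quantifier alternation hierarchy collapses on $\C$ if and only if $\C$ has bounded rank \cite{GPSST}.
\item[(C)] $\C$ has bounded rank if and only if it is a transduction of a class of bounded tree rank (see \cite{GM}).
\end{enumerate}

\begin{table}[ht]
\centering\small
\begin{tabular}{l|l|l}
\hline
Classes & Elementary model checking & Alternation collapse\\
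\hline
Bounded pathwidth & Always \cite{Lam} & Always \cite{GPSST}\\
Subgraph-closed & Classified up to a gap \cite{GPSST}; & Classified \cite{GPSST}\\
 & gap closed in Corollary~\ref{cor:monotone} & \\
Hereditary, graphs & Classified (Theorem~\ref{thm:elem}) & Classified (Theorem~\ref{thm:rank})\\
Hereditary, colored structures & Classified (Theorem~\ref{thm:elem}) & Classified (Theorem~\ref{thm:rank})\\
\hline
\end{tabular}
\caption{Previous and new results. Only the algorithmic lower bounds are conditional.}
\end{table}

\paragraph*{Our result:} We settle all three conjectures. We prove (B), (C), and the hardness half of (A): a hereditary class of unbounded rank has no elementary model checking unless $\FPT=\AW$ (Theorems~\ref{thm:rank} and~\ref{thm:sparse}). Under the same assumption the other half of (A) is false as stated, and we determine its correct form. Theorem~\ref{thm:elem} shows that the following are equivalent.
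\begin{enumerate}
\item For some $d$, the complete trees of height $d$ that a formula can define in colorings of members of $\C$ have size elementary in the length of the formula.
\item Sentences of quantifier rank $q$ divide $\C$ into a number of types that is elementary in $q$.
\item Every formula can be rewritten on $\C$ with a fixed number of quantifier alternations and an elementary increase in length.
\item $\C$ has elementary model checking.
\end{enumerate}
Only the implication from the last item to the others uses a complexity assumption, the almost-everywhere form of the Exponential Time Hypothesis (ETH).

The equivalence of the second and fourth items explains where the tower comes from. The standard algorithms pay it because they distinguish all FO types, and one might hope that some class with many types has an algorithm that avoids distinguishing them. No hereditary graph class has one.

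Apart from (C), the results hold over any finite relational signature if inputs may carry vertex colors. For graphs, our lower bounds need no colors. For general signatures colors cannot be dropped, since uncolored linear orders have few types but unbounded rank.

\paragraph*{High-level proof overview} The algorithm of \cite{GPSST} deletes a few vertices, moves to a ball, and repeats this a constant number of times. In a dense graph one should replace deletions by \emph{flips}, which complement the edges between some vertex classes. The difficulty is to understand what happens when this strategy fails. Every attempted flip leaves some complicated ball, but these balls live in different flipped graphs. A lower bound needs a single obstruction that a reduction can construct.

We therefore begin with a notion of closeness that does not depend on a flip. Two vertices are \emph{linked} over a set $S$ if they belong to one of several tuples that can be permuted freely over $S$, and such permutations cannot separate the two vertices. In a graph, the typical example is an edge of an induced matching. If the class has no large half-graphs, then a small flip removes all interactions between vertices that are far apart along links. Unlike the edges of a flip, links survive an application of Ramsey's theorem.

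A greedy procedure now finds either a decomposition of constant depth or a large tree of tuples that are connected by links. One Ramsey argument makes this tree symmetric, and we call the result a \emph{pattern}. We never iterate Ramsey's theorem along the radius, which keeps all bounds elementary.

It remains to show that patterns are hard. A pattern need not resemble a tree. It can have additional relations between its levels, and without colors we cannot tell which role a vertex plays. We first show that its subtrees are definable with parameters. We then recover its nodes, one level at a time, as minimal infinite definable sets. This also creates spurious nodes, but these lie higher in the tree than their level indicates, and a formula that descends from the root can avoid them by counting.

\paragraph*{Paper organization} Definitions are in Section~\ref{sec:defs}. We then proceed as follows.
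\begin{enumerate}
\item Section~\ref{sec:basic} gives versions of Ramsey's and Gaifman's theorems with the bounds that we need.
\item Section~\ref{sec:dec} introduces links and proves that a stable structure has a decomposition or a pattern. It also computes a short description of a structure from a decomposition.
\item Section~\ref{sec:enc} encodes trees in patterns and in half-graphs.
\item Section~\ref{sec:final} derives the theorems.
\end{enumerate}

\paragraph*{Other related work} Our decompositions are a batched form of the Flipper game \cite{Flipper}, just as those of \cite{GPSST} are a batched form of the Splitter game \cite{GKS}. The idea of turning a constant number of rounds into a constant number of alternations is from \cite{GPSST}. Flips of relational structures were introduced by Przybyszewski and Toru\'nczyk \cite{PT}, and Lemma~\ref{lem:flip} plays a role similar to the metric conversion for graphs of Bonnet et al.\ \cite{Sep}. Gajarsk\'y and McCarty \cite{GM} characterized the interpretations of classes of tree rank two.

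The lower bounds use the coding of numbers by nested sets of Frick and Grohe \cite{FG}. Threshold graphs were shown to be hard by Lampis \cite{Lam14}, and the strictness of the alternation hierarchy goes back to Chandra and Harel \cite{CH}. Claim~2 in Lemma~\ref{lem:flip} and the construction in Lemma~\ref{lem:sorts} adapt stationarity and Cantor--Bendixson analysis from stability theory \cite{She}. Lemma~\ref{lem:center} selects a canonical member of a family of almost equal sets, in the spirit of \cite{BL}.

\section{Definitions and Preliminaries}\label{sec:defs}

Let $[n]=\{1,\dots,n\}$, $\tow(0,n)=n$ and $\tow(i+1,n)=2^{\tow(i,n)}$. A function is \emph{elementary} if it is bounded by $\tow(i,\cdot)$ for some $i$.

Fix a finite relational signature of arity at most $k$, where $k\ge2$. For graphs, $k=2$. Structures are finite unless we say otherwise, their elements are called vertices, and distances refer to the Gaifman graph. A class is \emph{hereditary} if it is closed under isomorphism and induced substructures. \emph{Colors} are additional unary predicates.

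Trees are rooted and have all leaves at the same distance from the root. The \emph{height} of a node is its distance to the leaves below it. Every node is below itself and is its own ancestor. The \emph{meet} of two nodes is their lowest common ancestor. The complete $m$-ary tree of height $D$ has leaf set $[m]^D$, ordered lexicographically. The signature, the heights of trees, and the number $t$ below are treated as constants.

\paragraph*{First Order Logic} The \emph{$q$-type} of a structure is the set of sentences of quantifier rank at most $q$ that it satisfies. A \emph{$\Sigma_c$ formula} is a prenex formula with at most $c$ quantifier blocks, the first existential. The \emph{atomic type} $\atp(\bar a/S)$ is the set of atomic formulas with parameters in $S$ that hold of $\bar a$. It includes equalities and ignores colors. We omit $S$ if it is empty.

A structure is \emph{$t$-stable} if there are no atomic formula $\alpha$ and tuples $\bar a_1,\dots,\bar a_t,\bar b_1,\dots,\bar b_t$ such that $\alpha(\bar a_i,\bar b_j)$ is true for all $i<j$ and false for all $i>j$. A class is \emph{stable} if all its members are $t$-stable for some fixed $t$. Note that this concerns atomic formulas only.

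\begin{defi}
A \emph{transduction} is a formula $\tau(x,y)$ that may use colors. From a class $\C$ it \emph{produces} all induced subgraphs of the graphs that it defines on colorings of members of $\C$. The class has \emph{bounded rank} if there are $d$ and a function $f$ such that no transduction of length at most $l$ produces the complete $f(l)$-ary tree of height $d$. It has \emph{bounded elementary rank} if this holds for some $d$ and some elementary $f$.
\end{defi}

\begin{defi}\label{def:props}
Let $\C$ be a class.
\begin{enumerate}
\item $\C$ has \emph{alternation collapse} if, for some $c$, every formula $\phi$ is equivalent on $\C$ to a $\Sigma_c$ formula. It has \emph{elementary collapse} if, for some $c$, the new formula can have length elementary in $|\phi|$.
\item $\C$ has \emph{few types} if the number of $q$-types of its members is elementary in $q$.
\item $\C$ has \emph{elementary model checking} if $M\models\phi$ can be decided for $n$-vertex $M\in\C$ in time $f(|\phi|)n^{O(1)}$ with $f$ elementary. Both $f$ and the exponent may depend on $\C$.
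\end{enumerate}
\end{defi}

These properties can also be read for colorings of members of $\C$, with $q$ colors in the second item. We prove upper bounds for the colored reading. We prove lower bounds for the uncolored reading if $\C$ is stable or is a class of graphs, and for the colored reading otherwise.

\paragraph*{Complexity assumptions} The statement $\FPT=\AW$ is equivalent to fixed-parameter tractability of FO model checking on all graphs. The \emph{almost-everywhere ETH} states that, for some $\varepsilon>0$, no algorithm running in time $O(2^{\varepsilon n})$ is correct on all $n$-variable 3-SAT instances for infinitely many $n$. We use this strengthening of the ETH because a class may contain hard instances only at a sparse set of sizes.

\paragraph*{Known results} A graph class has \emph{bounded tree rank} if there are $d$ and $f$ such that, for every $r$, no member contains as a subgraph the complete $f(r)$-ary tree of height $d$ with each edge subdivided at most $r$ times. It has \emph{bounded elementary tree rank} if this holds with $f$ elementary. Besides Ramsey's theorem for $k$-element sets, whose bounds are elementary, we use the following facts.
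\begin{enumerate}
\item[(F1)] A graph class that excludes some biclique as a subgraph has bounded rank if and only if it has bounded tree rank. Such a class then has bounded expansion \cite{GPSST}. Hence its graphs have \emph{star colorings} with boundedly many colors, that is, proper colorings in which any two colors induce a star forest \cite{NO}.
\item[(F2)] For every $d\ge3$ there is $\varepsilon>0$ such that, for large $m$, the formula with alternating OR and AND gates along the complete $m$-ary tree of height $d$ needs size $2^{m^\varepsilon}$ on unbounded fan-in circuits of depth $d-1$ \cite{Has}. (The functions in \cite{Has} are restrictions of these formulas.)
\item[(F3)] If some formula has the order property in a theory, then so does a formula $\gamma(x,y)$ in two single variables with parameters from some model \cite{Sim}. Here the order property means that there are infinite sequences with $\gamma(a_i,b_j)$ true exactly when $i<j$.
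\end{enumerate}

\section{Two Basic Lemmas}\label{sec:basic}

Both lemmas of this section are variants of standard facts. We prove them because the bounds matter.

\subsection{Symmetric Subtrees}

A sequence of tuples of equal length is \emph{indiscernible over $S$} if, for each $j\le k$, all increasing subsequences of length $j$ have the same atomic type over $S$. It is \emph{symmetric over $S$} if permuting its members does not change the atomic type of their concatenation over $S$.

\begin{obs}\label{obs:sym}
In a $t$-stable structure, a sequence of at least $t+2k$ tuples that is indiscernible over $S$ is symmetric over $S$.
\end{obs}
\begin{proof}
An atomic formula involves at most $k$ members, and its truth depends only on the order of their indices. If it does depend on this order, then it changes when we exchange some two indices that are consecutive in the order. Fix the remaining indices among the first $k$ and the last $k$ positions, and let these two range over $t$ middle positions. This contradicts $t$-stability.
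\end{proof}

A family of tuples indexed by the leaves of a tree is \emph{invariant} if applying an automorphism of the tree to the indices does not change the atomic type of the family.

\begin{lem}\label{lem:ramsey}
Fix $t,D$. For all $m,w$ there is $B$, elementary in $m+w$, such that every family of $w$-tuples indexed by $[B]^D$ in a $t$-stable structure is invariant on some complete $m$-ary subtree of height $D$.
\end{lem}
\begin{proof}
The \emph{shape} of a $k$-tuple of leaves records their order and the heights of their pairwise meets. We claim that for every $c$ there is $B$, elementary in $m+c$, such that every $c$-coloring of the $k$-tuples of leaves depends only on the shape on some $m$-ary subtree.

This is trivial for $D=0$. Otherwise, let $B'$ be the bound for height $D-1$, branching $m^2$ and $c^{k^k}$ colors, and consider the leaves $(j,\ell)$ with $\ell\in[B']^{D-1}$. By Ramsey's theorem there are $m$ indices on which the color of $((j_1,\ell_1),\dots,(j_k,\ell_k))$ depends only on $(\ell_1,\dots,\ell_k)$ and the order type of $(j_1,\dots,j_k)$. Color $(\ell_1,\dots,\ell_k)$ by the resulting function from order types to colors. Induction gives an $m^2$-ary tree $T'$. Below the $i$-th chosen index, keep an $m$-ary subtree of $T'$ that uses the $i$-th group of $m$ consecutive children of its root. In the resulting tree, the shape of a tuple determines both the order type of $(j_1,\dots,j_k)$ and the shape of $(\ell_1,\dots,\ell_k)$. This proves the claim.

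We may assume $m\ge t+2k$. Apply the claim to the coloring by atomic types. For an inner node, form one long tuple per child by concatenating the tuples below that child. This sequence is indiscernible over the entries of all remaining tuples, so it is symmetric over them. Permutations of the children of single nodes generate all automorphisms of the tree.
\end{proof}

\subsection{Similar Neighborhoods}

The next lemma follows the game proof of Gaifman's theorem \cite{EF}. Its factor of three will allow us to choose scattered sets greedily.

\begin{lem}\label{lem:local}
For every $q\ge1$ there are $\rho,g$, elementary in $q$, such that the following holds in every finite signature of arity at most $k$. Let the \emph{local type} of $v$ be the set of formulas of quantifier rank at most $g$ that hold of $v$ in its ball of radius $\rho$. Let $N,N'$ be structures. Suppose that for every set $\Lambda$ of local types, $m\le q$ and $\delta\le\rho$, if one structure has $m$ vertices with local types in $\Lambda$ at pairwise distance more than $3\delta$, then the other has $m$ such vertices at pairwise distance more than $\delta$. Then $N$ and $N'$ have the same $q$-type.
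\end{lem}
\begin{proof}
Let $\rho_j=3^{(q+2)j}$, $g_0=0$, $g_{j+1}=g_j+q+k\rho_{j+1}$, $\rho=\rho_q$ and $g=g_q$. Distance at most $\delta$ is expressible with quantifier rank $k\delta$. In the Ehrenfeucht--Fra\"iss\'e game, when $j$ moves remain, Duplicator ensures that the $\rho_j$-neighborhoods of the played tuples $\bar a,\bar a'$, with these tuples marked, have the same $g_j$-type.

Suppose that $j+1$ moves remain and Spoiler plays $b$ in $N$. Put $e=2\rho_j+1$. If $b$ is within distance $e$ of $\bar a$, then the existence of a suitable answer is expressible in the $\rho_{j+1}$-neighborhood with rank $g_{j+1}$, so there is an answer.

Otherwise, let $X$ and $X'$ be the sets of vertices of $N$ and $N'$ whose marked $\rho_j$-ball has the same $g_j$-type as that of $b$. Any vertex of $X'$ at distance more than $e$ from $\bar a'$ is an answer, since the new neighborhoods are disjoint unions of equivalent parts. Suppose that there is none. Let $f(\delta)$ be the largest size of a subset of $X'$ with pairwise distances more than $\delta$. Then $f(2e)<q$, so $f(\delta)=f(3\delta)=m$ for some $m<q$ and some $\delta=3^i\cdot2e$ with $i<q$.

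Since $e+3\delta+\rho_j\le\rho_{j+1}$, two facts transfer from $N'$ to $N$. The set $X$ has $m$ vertices within distance $e$ of $\bar a$ at pairwise distance more than $3\delta$, and it has no vertex whose distance from $\bar a$ lies in $(e,e+3\delta]$. Adding $b$ gives $m+1$ vertices of $X$ at pairwise distance more than $3\delta$. The hypothesis yields $f(\delta)>m$, a contradiction.
\end{proof}

\section{Decompositions and Their Obstructions}\label{sec:dec}

We define links in Section~\ref{sec:links} and use them to construct a flip in Section~\ref{sec:flip}. Section~\ref{sec:greedy} proves the main structural lemma, and Section~\ref{sec:desc} shows how to use a decomposition.

\subsection{Links}\label{sec:links}

We view a sequence of tuples of equal length as the rows of a matrix. Let $W$ be a matrix that is symmetric over $S$. For a permutation $\pi$ of the rows and a set $C$ of columns, let $\pi^C$ apply $\pi$ within the columns of $C$ and leave the other columns in place. We call $C$ \emph{free over $S$} if every $\pi^C$ preserves $\atp(W/S)$. Two columns are \emph{tied over $S$} if no set that is free over $S$ contains exactly one of them. When no set is mentioned, we mean $S=\emptyset$.

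\begin{lem}\label{lem:free}
Let $W$ be symmetric over $S$ with at least $2k$ rows. The sets free over $S$ are exactly the unions of classes of columns tied over $S$. They do not change if we delete rows, as long as $2k$ rows remain.
\end{lem}
\begin{proof}
The permutations of cells that preserve $\atp(W/S)$ form a group. It contains all permutations of whole rows, so free sets are closed under complement. If $C,C'$ are free, then the commutator of $\pi^C$ and $\tau^{C'}$ is $[\pi,\tau]^{C\cap C'}$. Hence every even permutation can be applied to $C\cap C'$. An atomic formula involves at most $k$ rows, and on these any permutation agrees with an even one, because there are at least $k+2$ rows. Thus $C\cap C'$ is free, and the free sets form a Boolean algebra.

For the second statement, an atomic formula and its image under $\pi^C$ involve at most $2k$ rows. By symmetry we may assume that these are among the remaining rows.
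\end{proof}

\begin{defi}
Let $\kappa=k(2^k+1)$. A \emph{witness over $S$} for distinct vertices $u,v$ is a matrix with $2k$ rows and at most $\kappa$ columns that is symmetric over $S$, and whose first row contains $u$ and $v$ in columns tied over $\emptyset$. The \emph{link graph} $\Gamma_S$ joins the pairs that have a witness over $S$.
\end{defi}

For example, consider a symmetric matrix in a graph with two columns and distinct entries. Its columns are tied exactly when the edges between them form a perfect matching or the complement of one. Enlarging $S$ can only remove links. The graph $\Gamma_S$ is computable in polynomial time, and is defined by a formula with parameters in $S$ of length $\poly(|S|)$.

The next lemma says that a link cannot be broken by placing its witness in a larger symmetric configuration.

\begin{lem}\label{lem:robust}
Let $W$ be a witness over $S$ for the vertices in its cells $(1,a)$ and $(1,b)$, where columns $a,b$ are tied. Let $Z$ be a symmetric matrix with $2k$ rows and one column for each cell of $W$. Suppose that its last row lists the entries of $W$ and its other rows have entries in $S$. Then the columns $(1,a)$ and $(1,b)$ of $Z$ are tied.
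\end{lem}
\begin{proof}
For a permutation $\pi$ of $[2k]$, let $\pi_j$ move the cell in column $(i,c)$ to column $(\pi(i),c)$, for all $i,c$, within row $j$ of $Z$. Since $W$ is symmetric over $S$, the map $\pi_{2k}$ preserves $\atp(Z)$. By symmetry of $Z$, so does every $\pi_j$. Applying $\pi$ in all rows shows that the maps $(i,c)\mapsto(\pi(i),c)$ preserve the free sets of $Z$, and hence its ties.

Let $C$ be the set of all $c$ such that some column $(i,c)$ is tied to $(1,a)$. Then $[2k]\times C$ is a union of images of a tie class, so it is free in $Z$. Let $\tau$ exchange the first and last rows of $Z$ on these columns. The map $\tau\pi_1\tau$ preserves $\atp(Z)$, and it acts on the last row as $\pi^C$ acts on $W$. So $C$ is free in $W$. As $a\in C$, we get $b\in C$.

Thus $(1,a)$ is tied to some $(i,b)$. If $i\ne1$, then $(i',a)$ is tied to $(i'',b)$ whenever $i'\ne i''$. The chain $(1,a),(2,b),(3,a),(1,b)$ finishes the proof.
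\end{proof}

\subsection{Flipping Operation}\label{sec:flip}

We now show that, in a stable structure, links account for all interactions that a few parameters cannot predict.

\begin{lem}\label{lem:flip}
Given an $n$-vertex $t$-stable structure $M$ and $S\subseteq V(M)$, we can compute a set $S^*\supseteq S$ and a structure $N$ on $V(M)$, in a new signature of arity at most $k$, such that:
\begin{enumerate}
\item every relation of $N$ is quantifier-free definable in $M$ with parameters in $S^*$;
\item for tuples of length at most $k$, the atomic type in $N$ determines the atomic type over $S$ in $M$;
\item vertices adjacent in $N$ are at distance less than $k$ in $\Gamma_S$.
\end{enumerate}
The size of $S^*$ and of the new signature is at most $f(|S|)$, and the running time is $f(|S|)n^{O(1)}$, for an elementary $f$.
\end{lem}
\begin{proof}
For a set $P$, we first construct $P^+\supseteq P$ such that every $k$-tuple is the last row of a matrix with $2k+1$ rows that is symmetric over $P$ and has its other rows in $P^+$. Start with $P$ and repeatedly add the entries of a tuple for which this fails. No $t+2k$ of the added tuples form a subsequence that is indiscernible over $P$, since by Observation~\ref{obs:sym} the last of them would not have failed. By Ramsey's theorem, $|P^+|$ is elementary in $|P|$. The property also holds for shorter tuples, by deleting columns.

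Put $S_0=S$, $S_{i+1}=S_i^+$ and $S^*=S_{kt}$. Call a nonempty tuple of length at most $k$ a \emph{bond} if every tuple with the same atomic type over $S^*$ induces a connected subgraph of $\Gamma_S$. For each atomic type over $S^*$ of a bond, give $N$ a relation consisting of the tuples of that type. Properties 1 and 3 and the bounds are immediate.

For property 2, call a pair $(\bar a,\bar b)$ of total length at most $k$ \emph{separated} if no subtuple that uses positions of both $\bar a$ and $\bar b$ is a bond.

\smallskip\noindent\emph{Claim 1. If $(\bar a,\bar b)$ is separated and $i<kt$, then some tuple $\bar a^i$ in $S_{i+1}$ satisfies $\atp(\bar a^i\bar b/S_i)=\atp(\bar a\bar b/S_i)$.}

Let $W$ be the matrix with last row $\bar a\bar b$ that is provided by the definition of $S_i^+$. Let $C$ be a class of columns tied over $S_i$, and let $\bar y$ be the part of the last row in $C$. We show that $\bar y$ is a bond.

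Exchange the first and last rows on $C$, and then delete the last row. By Lemma~\ref{lem:free}, the result is symmetric over $S_i$ and has the same free sets over $S_i$ as $W$. For each set of columns that is not free over $S_i$, at most $k$ parameters from $S_i$ show this. Append these parameters as constant columns. We obtain a matrix with at most $\kappa$ columns, symmetric over $S$, in which the columns of $C$ are tied over $\emptyset$. Its first row contains $\bar y$, and all other cells have entries in $S^*$. It therefore remains a witness if we replace $\bar y$ by any tuple of the same atomic type over $S^*$. So $\bar y$ is a bond.

It follows that each class $C$ lies within $\bar a$ or within $\bar b$. Hence the columns of $\bar a$ are free over $S_i$, and we take $\bar a^i$ from the first row of $W$.

\smallskip\noindent\emph{Claim 2. Let $(\bar a,\bar b)$ and $(\bar c,\bar d)$ be separated, and let $i+t\le kt$. If $\bar a,\bar c$ have the same atomic type over $S_{i+t}$, and so do $\bar b,\bar d$, then $\atp(\bar a\bar b/S_i)=\atp(\bar c\bar d/S_i)$.}

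Otherwise we may assume that an atomic formula $\alpha$ with parameters in $S_i$ holds of $(\bar a,\bar b)$ and fails for $(\bar c,\bar d)$. For $i\le j<i+t$, Claim 1 gives tuples $\bar a^j$ and $\bar d^j$ in $S_{j+1}$ that can replace $\bar a$ and $\bar d$ in these pairs without changing their atomic types over $S_j$. For $j<l$ we have
\[
\alpha(\bar a^j,\bar d^l)\iff\alpha(\bar a^j,\bar d)\iff\alpha(\bar a^j,\bar b)\iff\alpha(\bar a,\bar b),
\]
while for $j>l$ we have
\[
\alpha(\bar a^j,\bar d^l)\iff\alpha(\bar a,\bar d^l)\iff\alpha(\bar c,\bar d^l)\iff\alpha(\bar c,\bar d).
\]
This contradicts $t$-stability and proves the claim.

\smallskip
Now take two tuples of length at most $k$ with the same atomic type in $N$. Single vertices are bonds, and the union of two overlapping bonds within a tuple is a bond. So the maximal bonds partition the positions, in the same way for both tuples. Corresponding parts have the same atomic type over $S_{kt}$. By Claim 2 and induction, corresponding unions of $j$ parts have the same atomic type over $S_{(k-j+1)t}$. There are at most $k$ parts, so property 2 follows.
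\end{proof}

\subsection{Finding a Decomposition or a Pattern}\label{sec:greedy}

\begin{defi}
Fix a structure $M$ and numbers $r,s$. A set $X\subseteq V(M)$ has an \emph{$(r,s)$-decomposition of depth $0$} if $|X|\le s$. An \emph{$(r,s)$-decomposition of depth $i+1$} consists of a set $S\subseteq V(M)$ with $|S|\le s$ and, for every $v\in X$, a decomposition of depth $i$ of the set of vertices of $X$ within distance $r$ of $v$ in $\Gamma_S$.
\end{defi}

Link graphs are always taken in all of $M$. A decomposition of $X$ restricts to every subset of $X$ and to every smaller radius.

\begin{defi}
Let $m\ge2k$. A \emph{pattern} of \emph{height} $D$, \emph{width} $w$ and \emph{branching} $m$ is a family of $w$-tuples $(\bar z_\ell)_{\ell\in[m]^D}$ with the following properties. Here $x_\ell$ is the first entry of $\bar z_\ell$, and $\Out(\eta)$ is the set of entries of the tuples $\bar z_\ell$ with $\ell$ not below $\eta$.
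\begin{enumerate}
\item[(P1)] The family is invariant.
\item[(P2)] For every leaf $\ell$ we have $x_\ell\notin\Out(\ell)$.
\item[(P3)] If $\eta$ is not the root and $\ell,\ell'$ are leaves below it, then $x_\ell$ and $x_{\ell'}$ are joined by a path of links that have witnesses over $\Out(\eta)$ with all entries in $\bar z_\ell\bar z_{\ell'}$.
\end{enumerate}
\end{defi}

\begin{lem}\label{lem:structure}
Fix $t,d$. For every $r$ there is $w=O(r)$, and for every $m\ge2k$ there is $s$ elementary in $r+m$, with the following property. If a $t$-stable structure $M$ has no pattern of height $d+1$, width $w$ and branching $m$, then $V(M)$ has an $(r,s)$-decomposition of depth $d$. It can be computed in time $(sn)^{O(1)}$.
\end{lem}
\begin{proof}
Let $D=d+1$ and $w=1+2k\kappa rD$. Take $B$ from Lemma~\ref{lem:ramsey} and put $s=wB^D$. We try to choose $w$-tuples for the leaves of $[B]^D$ from left to right. At any time, $S$ denotes the set of entries of the tuples chosen so far, so $|S|\le s$.

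The procedure $\mathrm{Fill}(\eta,X)$ either chooses tuples for all leaves below the inner node $\eta$, or fails and undoes its choices. Each call other than the initial one comes with a set $S_\eta$ and a vertex $v_\eta$ such that $X$ lies within distance $r$ of $v_\eta$ in $\Gamma_{S_\eta}$. The procedure processes the children $\nu$ of $\eta$ in order.
\begin{enumerate}
\item Suppose that $\nu$ is a leaf. If $X\subseteq S$, fail. Otherwise choose $x_\nu\in X\setminus S$. For every inner ancestor $\mu$ of $\nu$ other than the root, take a path of length at most $r$ from $x_\nu$ to $v_\mu$ in $\Gamma_{S_\mu}$. Let $\bar z_\nu$ list $x_\nu$ and witnesses for all links on these paths, padded with copies of $x_\nu$.
\item Suppose that $\nu$ is an inner node. Set $S_\nu=S$ and try each $v_\nu\in X$, calling $\mathrm{Fill}$ on $\nu$ and the vertices of $X$ within distance $r$ of $v_\nu$ in $\Gamma_S$. Keep the first successful call. If there is none, fail.
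\end{enumerate}
By induction, a failing call at height $i+1$ yields a decomposition of its set $X$ of depth $i$. There are at most $(Bn)^{D}$ calls. It remains to show that the call on the root and $V(M)$ fails.

Suppose that it succeeds. Apply Lemma~\ref{lem:ramsey} and keep only an invariant $m$-ary subtree. Let $\eta$ be the rightmost node of some height less than $D$ in this subtree. All leaves that are not below $\eta$ were filled before $\eta$. If $\eta$ is a leaf, this gives (P2) for $\eta$. Otherwise it gives $\Out(\eta)\subseteq S_\eta$, and the paths to $v_\eta$ give (P3) for $\eta$. Invariance transfers these properties to all nodes of the same height. So $M$ has the excluded pattern.
\end{proof}

The width above does not depend on the branching. We can therefore measure a class by how one grows with the other.

\begin{defi}
For a stable class $\C$ and $d\ge1$, let $\br_d(w)$ be the supremum of the branchings of patterns of height $d+1$ and width $w$ in members of $\C$, or $0$ if there are none. For an unstable class let $\br_d(w)=\infty$. We call $\C$ \emph{shallow} if some $\br_d$ takes only finite values, and \emph{elementarily shallow} if some $\br_d$ is elementary.
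\end{defi}

Since tuples can be padded, $\br_d$ is non-decreasing.

\subsection{Short Descriptions}\label{sec:desc}

The \emph{$q$-type of $\bar a$ on $X$} is the set of formulas of quantifier rank at most $q$ that hold of $\bar a$ when all quantifiers range over $X$. The tuple $\bar a$ need not lie in $X$. A \emph{$q$-description} of $(X,\bar a)$ is a formula $\chi(\bar y)$ with an extra unary predicate $U$ that holds of $\bar a$ when $U=X$, and that determines this type. That is, in any structure, every tuple satisfying $\chi$ has this same $q$-type on $U$.

\begin{lem}\label{lem:desc}
Fix $t,i$. There are a constant $c$ and elementary functions $r,f$ with the following property. Given a $t$-stable structure with $p$ colors, a tuple $\bar a$, and a set $X$ with an $(r(q),s)$-decomposition of depth $i$, we can compute a $\Sigma_c$ formula that is a $q$-description of $(X,\bar a)$. Its length is at most $L=f(q+s+p+|\bar a|)$, and the running time is $Ln^{O(1)}$.
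\end{lem}
\begin{proof}
For $i=0$, list the vertices of $X$, say that $U$ has no others, and state all atomic facts about them and $\bar a$, including colors.

For $i>0$, take $\rho,g$ from Lemma~\ref{lem:local}. Let $r(q)$ be the larger of $k\rho$ and the radius needed for $g$-descriptions at depth $i-1$. Let $S$ be the first set of the decomposition. Apply Lemma~\ref{lem:flip} to $S$ together with the entries of $\bar a$, obtaining $N$ and an enumeration $\bar s$ of $S^*$. Add the colors to $N$. From now on, distances are measured in $N[X]$.

For $v\in X$, the ball $Y_v$ of radius $\rho$ around $v$ lies within distance $k\rho$ of $v$ in $\Gamma_S$. So it has a decomposition of depth $i-1$, and we compute a $g$-description of $(Y_v,\bar sv)$. In it, replace $U$ by the existential formula that defines the ball of radius $\rho$ around $y$ in $N[U]$. This gives a formula $\lambda_v(\bar s,y)$ that holds at $y=v$ and, in any structure, determines the local type of $y$ in $N[U]$. These formulas have elementary length. With variables numbered consecutively, only elementarily many of them are distinct.

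For each distinct $\lambda$, let $X_\lambda=\{v:\lambda_v=\lambda\}$. Choose a sequence $Z_\lambda$ of $q$ vertices of $X_\lambda$, repetitions allowed, each as far as possible from the previous ones. Let $\delta_\lambda$ be the largest distance from a vertex of $X_\lambda$ to $Z_\lambda$, possibly infinite. Then the members of $Z_\lambda$ are pairwise at distance at least $\delta_\lambda$.

The description $\chi$ states the atomic facts about $\bar a$, including colors, and asserts that there are $\bar s$ and sequences $Z_\lambda$ in $U$ such that:
\begin{enumerate}
\item every atomic formula with parameters in $\bar a$ is equivalent to its quantifier-free translation into the relations of $N$, which exists by property 2 of Lemma~\ref{lem:flip};
\item the members of $Z_\lambda$ satisfy $\lambda$, and the distances between all members of all these sequences are as in $N[X]$, where all values above $\rho$ are identified;
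\item every $y\in U$ satisfies some $\lambda$ such that $\delta_\lambda>\rho$ or $y$ is within distance $\delta_\lambda$ of $Z_\lambda$.
\end{enumerate}
Relations of $N$ are written out using their quantifier-free definitions from $\bar s$. The length is elementary, and the number of quantifier blocks in prenex form grows by a constant. There are at most $n$ recursive calls.

Consider two models of $\chi$. Suppose that in one of them $N[U]$ has $m\le q$ vertices with local types in $\Lambda$ at pairwise distance more than $3\delta$, where $\delta\le\rho$. For each of them choose $\lambda$ as in item 3. In both models, the members of these sequences $Z_\lambda$ have local types in $\Lambda$. If some chosen $\lambda$ has $\delta_\lambda>\delta$, then $Z_\lambda$ supplies $q$ vertices at pairwise distance more than $\delta$. Otherwise, move each of the $m$ vertices by at most $\delta$ into its $Z_\lambda$, which leaves them pairwise more than $\delta$ apart. By item 2 these distance bounds also hold in the other model. Lemma~\ref{lem:local} shows that the two structures $N[U]$ have the same $q$-type, and item 1 translates this into the required statement.
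\end{proof}

\section{Encoding Trees}\label{sec:enc}

We now turn to lower bounds. In Sections~\ref{sec:blob} and~\ref{sec:sorts} we fix a pattern of height $D$, width $w$ and branching $m$ in a structure $M$, and recover its tree by formulas of length $\poly(w)$. These formulas depend only on $D$, $w$ and the signature. In Section~\ref{sec:code} we use them to encode arbitrary trees.

\subsection{Defining Subtrees with Parameters}\label{sec:blob}

The truth of an atomic formula on entries of the pattern depends only on their positions in their tuples and on the heights of the meets of their leaves. This information is a \emph{table} of $\poly(w)$ bits. The same table defines a family $(\bar z_\ell)_{\ell\in\mathbb N^D}$ and an infinite structure $P$ on its entries. Indeed, any $k+2$ leaves can be moved into $[m]^D$ by an automorphism of the infinite tree, so the prescribed equalities and relations are consistent. For the same reason, (P1)--(P3) hold in $P$.

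The automorphism group $\G$ of the infinite tree acts on $P$ by automorphisms. Write $\G_\eta$ for the stabilizer of a node $\eta$. For a subtree $T$ of height $D$, let $P(T)$ be induced by the tuples at the leaves of $T$. If every node of $T$ has at most $m$ children, then $P(T)$ is isomorphic to an induced substructure of $M$.

\begin{obs}\label{obs:transfer}
If every inner node of $T$ has at least $b$ children, then $P(T)$ and $P$ agree on all formulas of length less than $b$, evaluated at tuples of $P(T)$.
\end{obs}
\begin{proof}
Given fewer than $b$ vertices of $P(T)$, any vertex of $P$ can be moved into $P(T)$ by an element of $\G$ that fixes them. The statement follows by induction on formulas.
\end{proof}

If $\G$ acts on a set and the stabilizer of an element is $\G_\eta$, we call $\eta$ the \emph{home} of that element.

\begin{obs}\label{obs:home}
An element fixed by $\G_\nu$ has a home, which is an ancestor of $\nu$.
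\end{obs}
\begin{proof}
Let $H$ be its stabilizer. Choose $g\in H$ such that the meet $\eta$ of $\nu$ and $g\nu$ is as high as possible. Then $H\subseteq\G_\eta$. Every node below $\eta$ at the height of $\nu$ meets $\nu$ or $g\nu$ exactly at $\eta$. Since $H$ contains $\G_\nu$ and $\G_{g\nu}$, it acts transitively on these nodes. As it contains $\G_\nu$, it equals $\G_\eta$.
\end{proof}

In particular every vertex of $P$ has a home. By (P2), the home of $x_\ell$ is $\ell$. A vertex outside $\Out(\eta)$ has its home below $\eta$. Let $X_\eta=\{x_\ell:\ell\text{ is below }\eta\}$.

\begin{lem}\label{lem:blob}
There is a formula $\beta(y;\bar u)$ of length $\poly(w)$ such that, for every node $\eta$, some choice of $\bar u$ defines a set $B_\eta\supseteq X_\eta$ all of whose vertices have their homes below $\eta$.
\end{lem}
\begin{proof}
An equality between two extra parameters lets $\beta$ define all of $P$, which handles the root. Let $\eta$ be another node, and put $e=2k\kappa$. Choose a complete $2ke$-ary subtree $T_0$ of height $D$ that contains the parent of $\eta$ but not $\eta$. Let $S$ be the vertex set of $P(T_0)$, so that $|S|=O(w)$. Let $B_\eta$ be the ball of radius $2w$ in $\Gamma_S$ around a vertex of $X_\eta$, where $\Gamma_S$ is computed in $P$. Since $S\subseteq\Out(\eta)$, property (P3) gives $X_\eta\subseteq B_\eta$.

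It remains to show that $\Gamma_S$ has no link between a vertex $u\notin\Out(\eta)$ and a vertex $v\in\Out(\eta)$. Suppose that $W$ is a witness for such a link. For each of its at most $e$ cells, choose a leaf whose tuple contains the entry. The leaf for $u$ is below $\eta$, and we choose the leaf for $v$ not below $\eta$.

For each chosen leaf outside $T_0$, consider its highest ancestor outside $T_0$. For every such node $\mu$, select $2k-1$ siblings $\mu_1,\dots,\mu_{2k-1}$ in $T_0$ that are not ancestors of chosen leaves, using different siblings for different $\mu$. The subtrees at all the nodes $\mu$ and $\mu_i$ are then pairwise disjoint. Fix isomorphisms from the subtree at $\mu$ to those at the $\mu_i$ that send the chosen leaves into $T_0$.

Let $Z$ have the entries of $W$ as its last row, and their images under the $i$-th isomorphisms as its $i$-th row. Cells whose leaves lie in $T_0$ give constant columns. For each $\mu$, every permutation of its $2k$ subtrees along these isomorphisms belongs to $\G$. Hence $Z$ is symmetric, and the columns whose leaves are below $\mu$ form a free set. For $\mu=\eta$, this set separates the columns of $u$ and $v$. All rows but the last have entries in $S$, so this contradicts Lemma~\ref{lem:robust}.
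\end{proof}

\subsection{Removing the Parameters}\label{sec:sorts}

A sentence cannot tell which parameters of $\beta$ are the intended ones. We use instead the symmetry of \emph{all} definable sets. Below, ``almost'' means up to finitely many elements.

A \emph{sort} is a set of tuples of $P$ modulo an equivalence relation, both defined without parameters by formulas of length $\poly(w)$. The tuples are the \emph{names} of its elements. A sort is \emph{tame} if $\G$ has at most $w$ orbits on it and each element has a home. An orbit has at most one element with a given home. A \emph{fan with apex $\nu$} is a nonempty set consisting of all elements of one orbit whose homes are children of $\nu$. It has one element for each child.

\begin{obs}\label{obs:fan}
Let $A$ be a subset of a tame sort, definable with parameters $\bar u$. Call a node \emph{pinned} if it is the root or an ancestor of the home of an entry of $\bar u$. Let $\theta=(D+1)(|\bar u|+1)w$. There are at most $\theta$ pinned nodes and at most $\theta$ elements with pinned homes. In each fan, $A$ contains all or none of the elements with unpinned homes. Consequently, $A$ is infinite if and only if $|A|>\theta$, if and only if $A$ almost contains a fan.
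\end{obs}
\begin{proof}
The bounds are immediate, and exchanging the subtrees at two unpinned siblings fixes $\bar u$.
\end{proof}

Thus finiteness is expressible with a polynomial increase in formula length.

\begin{lem}\label{lem:sorts}
There are nonempty tame sorts $Q_0=V(P),Q_1,\dots,Q_D$ such that all homes in $Q_h$ have height at least $h$. Each name $\bar u$ of an element of $Q_{h+1}$ defines an infinite set $A_{\bar u}\subseteq Q_h$, by a formula of length $\poly(w)$. If the home $\nu$ of this element has height exactly $h+1$, then every fan almost contained in $A_{\bar u}$ has apex $\nu$.
\end{lem}
\begin{proof}
Along with $Q_h$ we construct an orbit $O_h\subseteq Q_h$ whose homes have height $h$, and a family $\F_h$ of subsets of $Q_h$. The family is closed under complement and consists of the instances of one formula. We maintain the following condition.
\begin{quote}
$(*)$ For every node $\eta$ of height at least $h$, some $B^h_\eta\in\F_h$ contains all elements of $O_h$ with homes below $\eta$, and only elements with homes below $\eta$.
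\end{quote}
For $h=0$, take the orbit of the vertices $x_\ell$, and the instances of $\beta$ and their complements.

Call $A\subseteq Q_h$ \emph{minimal} if it is an infinite intersection of at most $w$ members of $\F_h$ and no member of $\F_h$ splits it into two infinite parts. Two minimal sets are almost equal or almost disjoint. Let $Q_{h+1}$ consist of the classes $[A]$ of minimal sets under almost equality. A name is the parameter tuple $\bar u$ of a minimal set $A_{\bar u}$. Each $B\in\F_h$ gives the set $B'=\{[A]:B\text{ almost contains }A\}$, and these sets form $\F_{h+1}$. By Observation~\ref{obs:fan}, all of this is definable with a polynomial increase in length.

Every minimal set $A$ almost contains a fan, and this fan determines $[A]$. If its apex is $\nu$, then $\G_\nu$ fixes $[A]$, so $[A]$ has a home that is an ancestor of $\nu$. The fans within one orbit are permuted transitively by $\G$, so $Q_{h+1}$ has at most $w$ orbits. Since every apex has height at least $h+1$, both statements about heights follow.

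To restore $(*)$, put $B^{h+1}_\eta=(B^h_\eta)'$. If $[A]\in B^{h+1}_\eta$, then every fan almost contained in $A$ has its apex below $\eta$. If the home of $[A]$ were a proper ancestor of $\eta$, its stabilizer could move such a fan outside the subtree of $\eta$, which is impossible. So the home is below $\eta$.

Finally, let $\eta$ have height $h+1$, and let $F_\eta$ be the fan in $O_h$ with apex $\eta$. The set $B^h_\eta$ is almost equal to a union of at most $w$ fans, including $F_\eta$. As long as a member of $\F_h$ splits it into two infinite parts, keep the part that almost contains $F_\eta$. Each step discards a fan, so after fewer than $w$ steps we reach a minimal set $A_\eta$. The class $[A_\eta]$ has home $\eta$ and is determined by $F_\eta$. These classes therefore form an orbit $O_{h+1}$. For every ancestor $\mu$ of $\eta$ we have $F_\eta\subseteq B^h_\mu$, and so $[A_\eta]\in B^{h+1}_\mu$.
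\end{proof}

With one color we can recover the tree exactly.

\begin{lem}\label{lem:center}
Color the set $X$ of all vertices $x_\ell$. For each $h\le D$, the relation ``$\ell$ and $\ell'$ have the same ancestor of height $h$'' is definable on $X$ without parameters, by a formula of length $\poly(w)$.
\end{lem}
\begin{proof}
Since $\G$ preserves $X$, Observations~\ref{obs:transfer} and~\ref{obs:fan} remain valid. The case $h=0$ is trivial. If the claim holds for $h<D$, then the nodes of height $h$ form a tame sort. Consider the family of sets $\{\nu:X_\nu\subseteq B\}$, where $B$ ranges over the instances of $\beta$. For every $\eta$ of height $h+1$, it contains the set $C_\eta$ of children of $\eta$. By Observation~\ref{obs:fan}, the members that are almost equal to some $C_\eta$ are exactly the infinite members that no member splits into two infinite parts.

Fix $\eta$ and consider the members almost equal to $C_\eta$, with distance $|A\mathbin\triangle A'|$. These distances are at most $\poly(w)$, so they can be compared by formulas of polynomial length. Let $A'$ have the largest distance $f$ from $C_\eta$. For any $A\ne C_\eta$, some $g\in\G_\eta$ moves the finite set $A'\mathbin\triangle C_\eta$ off $A\mathbin\triangle C_\eta$. Then $gA'$ has distance more than $f$ from $A$. Thus $C_\eta$ is the unique member that minimizes the largest distance to the others. This defines the sets $C_\eta$ and proves the claim for $h+1$.
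\end{proof}

\subsection{The Encoding}\label{sec:code}

Let $R$ be a tree of height $d$ whose leaves have colors from $[w]$. A \emph{tree sentence} is built from color tests, Boolean connectives, and quantifiers ``there is a child $y$ of $x$'', starting from a constant for the root.

\begin{lem}\label{lem:encode}
Fix a hereditary class $\C$ and $d\ge1$. There is a function $E(w)=2^{\poly(w)}$ such that the following holds for all $w\ge2$.
\begin{enumerate}
\item Every tree sentence $\psi$ can be translated, in time polynomial in $E(w)|\psi|$, into a sentence $\psi^*$ of length at most $E(w)|\psi|$. If $\psi$ has quantifier rank $q$, then $\psi^*$ has quantifier rank at most $E(w)(q+1)$.
\item For every $R$ with $E(w)|R|<\br_d(w)$ there is $M_R\in\C$ such that $M_R\models\psi^*$ if and only if $R\models\psi$, for all $\psi$. If $\C$ is stable or a class of graphs, then $M_R$ is uncolored. Otherwise it has at most $E(w)$ colors.
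\item Given a table of $\poly(w)$ bits that does not depend on $R$, we can compute $M_R$ in time $(E(w)|R|)^{O(1)}$. If $\br_d(w_0)=\infty$, then one fixed table serves for all $w\ge w_0$.
\item If only the leaf colors of $R$ vary, then all $M_R$ are induced in one structure of size $(E(w)|R|)^{O(1)}$. The presence and the colors of each vertex depend on the color of at most one leaf.
\item A transduction of length $\poly(w)$ produces from $\C$ the complete $m$-ary tree of height $d$ whenever $E(w)\le m<\br_d(w)$.
\end{enumerate}
\end{lem}
\begin{proof}
\emph{Stable classes.} Let $D=d+1$. There are finitely many tables of width $w$, so one of them occurs in $\C$ with branching $\br_d(w)$, or with unbounded branching if this is infinite. In the latter case, padding the tuples gives a table for every larger width. Let $P$ be the structure of the table. Let $\theta=\poly(w)$ be the bound of Observation~\ref{obs:fan} for the longest names in Lemma~\ref{lem:sorts}. Choose $b=\poly(w)$ larger than $2\theta$ and than the lengths of the formulas in Lemmas~\ref{lem:sorts} and~\ref{lem:center}.

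Build a tree $T$ from $R$ by replacing, from the root downwards, the subtree of every child by $b$ copies. Then give each leaf of color $c$ exactly $L_c=b(4w)^c$ children. Put $M_R=P(T)$. For a suitable $E$, this structure belongs to $\C$. Items 3 and 4 hold because a vertex is present exactly when its home is in $T$.

By Observation~\ref{obs:transfer}, the formulas of Lemma~\ref{lem:sorts} have the same meaning in $P(T)$ as in $P$. An element of a sort has a name in $P(T)$ exactly when its home is in $T$. In one direction, the stabilizer of the home can move any name into $P(T)$. In the other, automorphisms that fix a name fix the home, so the home is pinned by the name.

Call a name in $P(T)$ of an element of $Q_h$ \emph{tight} if the home has height exactly $h$. For $h\ge1$ this home is a copy of a node of $R$ of height $h-1$, which we say the name represents. Let $\bar u$ be a tight name with home $\nu$. By Lemma~\ref{lem:sorts} and Observation~\ref{obs:fan}, the elements of $A_{\bar u}$ with names in $P(T)$ are at most $\theta$ exceptions, together with between $1$ and $w$ elements for each unpinned child of $\nu$ in $T$. The latter have that child as their home, so their names are tight.

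We now translate $\psi$, so that each variable becomes a name.
\begin{itemize}
\item The root becomes an existentially quantified name of an element of $Q_D$. Such names exist and all are tight.
\item ``Some child of $\bar u$ satisfies $\psi_1$'' becomes ``there are $\theta+1$ names of distinct elements of $A_{\bar u}$, all satisfying $\psi_1^*$''. If a child satisfies $\psi_1$, then its copies supply $b-\theta>\theta$ such names. Conversely, one of any $\theta+1$ elements is not an exception. A universal quantifier over the $\theta+1$ names lets us write $\psi_1^*$ only once.
\item ``$\bar u$ has color $c$'' becomes ``$A_{\bar u}$ has between $L_c-\theta$ and $wL_c+\theta$ vertices''. These ranges are disjoint for different $c$.
\end{itemize}
This proves items 1 and 2. For item 5, apply Lemma~\ref{lem:center} with $T$ the complete $(m+1)$-ary tree. Reserve the last child of each inner node, and represent that node by a leaf below this child, colored with the height of the node. The parent relation on the unreserved nodes is then definable.

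\smallskip\noindent\emph{Unstable classes, with colors.} Ramsey's theorem gives arbitrarily long indiscernible sequences of tuples $\bar z_i=\bar a_i\bar b_i$ that violate stability for one atomic formula. We may assume that they all have the same atomic types. Extending the index set to $\mathbb Q$ gives an infinite structure $P$ whose finite substructures lie in $\C$. The order automorphisms of $\mathbb Q$ act on $P$ with finitely many orbits on tuples of each length, so $P$ is $\omega$-categorical and saturated. By (F3), some $\gamma(x,y)$ with parameters in $P$ has the order property in $P$.

Choose finitely many indices whose tuples contain the parameters. They cut $\mathbb Q$ into intervals. Write $z_i^a$ for entry $a$ of $\bar z_i$. The truth of $\gamma(z_i^a,z_j^b)$ depends only on $a,b$, on the intervals of $i,j$, and on how $i$ compares with $j$. If it never distinguished $i<j$ from $i>j$ within an interval, then between any two of finitely many vertex classes $\gamma$ would be constant outside a matching, and would not have the order property. So, after negating $\gamma$ if necessary, there are $a,b$ and an interval in which, for $i\ne j$, the formula $\gamma(z_i^a,z_j^b)$ holds exactly when $i<j$.

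Choose $i_1<j_1<\dots<i_{|R|}<j_{|R|}$ in this interval. Let $I_0$ consist of these indices and those of the parameters. Obtain $I_{l+1}$ from $I_l$ by adding a point in every gap and at both ends, until $l$ reaches the quantifier rank of $\gamma$. Keep the tuples indexed by the last set, and give color $l$ to the entries of the tuples indexed by $I_l$. Every rational can be moved into $I_{l+1}$ while fixing $I_l$. Hence $\gamma$ keeps its meaning on tuples indexed by $I_0$ if we restrict its quantifiers at nesting depth $l$ to color $l$.

Also color the parameters, the vertices $z^a_{i_e}$ and the vertices $z^b_{j_e}$. Comparing $\gamma$-neighborhoods now defines a linear order on the $|R|$ vertices $z^a_{i_e}$, in a structure with $O(|R|)$ vertices. Write $R$ along this order in preorder, using colors for heights and leaf colors. The parent of a node is the last preceding node whose height is larger by one. All five items follow.

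\smallskip\noindent\emph{Unstable graph classes, without colors.} For a word over $\{\mathsf a,\mathsf b\}$, form a graph on its positions in which an $\mathsf a$ is adjacent to a $\mathsf b$ exactly when the $\mathsf a$ comes first. Let the positions of each letter form a clique or an independent set. By Ramsey's theorem, for one of these four choices $\C$ contains the graphs of all words.

List $R$ in preorder. Write $\mathsf b^j$ for an inner node of height $j$ and $\mathsf b^{d+c}$ for a leaf of color $c$, and separate these runs by single letters $\mathsf a$. Add $\mathsf a^{d+w+1}$ at the start and $\mathsf a^{d+w+2}$ at the end.

Call two vertices twins if they have the same adjacency to all other vertices. The twin classes are exactly the runs. Indeed, two runs of one letter are distinguished by a letter between them. Moreover, every $\mathsf b$ distinguishes the first run from the last, whereas no $\mathsf a$ distinguishes two other vertices of these runs. We can therefore define the first and last runs by their sizes, then the $\mathsf b$-vertices, and then the order of their runs by inclusion of neighborhoods among the $\mathsf a$-vertices. Counting twins recovers $R$ and gives items 1--4. Item 5 was proved in the previous case.
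\end{proof}

\section{Putting Everything Together}\label{sec:final}

We compare each property of the introduction with the functions $\br_d$. Decompositions give the upper bounds, and the encoding gives first the logical and then the algorithmic lower bounds. We finish with the consequences for sparse graphs.

We need one more standard notion. In a tree with $w\ge2$ leaf colors, the \emph{value} of a leaf is its color, and the value of an inner node is the set of values of its children. The numbers of values satisfy $n_0=w$ and $n_{j+1}=2^{n_j}-1$, so $\tow(j,w-1)<n_j\le\tow(j,w)$. Number the nonempty sets by their binary characteristic vectors. Then the $i$-th value of height $j$ is realized by a tree in which each node has at most $i$ children. Trees of height $d$ with different values are distinguished by a tree sentence of quantifier rank $d$. For fixed height, equality of the values of two nodes is expressed by a formula of length $O(w)$, which says recursively that every child of either node has an equal child in the other.

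\subsection{The Dichotomy}

\begin{lem}\label{lem:upper}
A shallow class has alternation collapse and bounded rank. An elementarily shallow class has elementary collapse, few types, elementary model checking and bounded elementary rank. All of this holds with colors.
\end{lem}
\begin{proof}
Fix $d$ witnessing the assumption. Given $q$, take $r(q)$ from Lemma~\ref{lem:desc}, take $w$ from Lemma~\ref{lem:structure}, and choose $m\ge2k$ larger than $\br_d(w)$. Every member has an $(r(q),s(q))$-decomposition of depth $d$, for some function $s$. In the elementarily shallow case we take $m$ from an explicit tower bound. Then $s$ is elementary and the decomposition can be computed within the required time.

Apply Lemma~\ref{lem:desc} with $X=V(M)$. There is a constant $h$ such that, with $p$ colors, tuples of length at most $q$ receive at most
\begin{equation}\label{eq:types}
\tow(h,q+s(q)+p)
\end{equation}
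distinct $q$-descriptions over the whole class. This bounds the number of $q$-types. A formula of length at most $q$ is equivalent on the class to the disjunction of the descriptions of the tuples satisfying it, with $U$ replaced by truth. This gives both collapse statements.

To decide a sentence $\phi$, put $q=|\phi|$, discard the colors that $\phi$ does not mention, and evaluate it recursively. At a quantifier, with $\bar a$ the tuple chosen so far, compute the description of $\bar ab$ for every vertex $b$. Continue with one $b$ for each description. Tuples with equal descriptions satisfy the same subformulas, so this is correct. By \eqref{eq:types}, the recursion tree has elementary size.

Finally, let $d'=h+2$ and consider a transduction of length at most $l$. Put $q=l+d'+1$ and $p=2q+s(q)$. Suppose that it produces the complete $\tow(d',p)$-ary tree of height $d'$. Mark the nodes by their heights. Colorings of the leaves with $p$ colors realize all values of height $d'$, so they give more than $\tow(d',p-1)$ different $q$-types, using at most $q+p$ colors. But \eqref{eq:types} allows only $\tow(h,2p)$, a contradiction. This proves both statements about rank.
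\end{proof}

\begin{lem}\label{lem:logic}
Let $\C$ be hereditary. If it has bounded rank or alternation collapse, then it is shallow. If it has bounded elementary rank, elementary collapse or few types, then it is elementarily shallow.
\end{lem}
\begin{proof}
The statements about rank follow from item 5 of Lemma~\ref{lem:encode}.

Suppose that every sentence is equivalent on $\C$ to a $\Sigma_c$ sentence, and let $d=c+3$. Let $R$ be the complete $m$-ary tree of height $d$, with leaf colors $1,2$ viewed as input bits. A fixed tree sentence $\psi$ expresses the function in (F2). Given $w$, let $e$ be the length of a $\Sigma_c$ sentence equivalent to $\psi^*$. If $E(w)|R|<\br_d(w)$, expand its quantifiers over the common structure in item 4 of Lemma~\ref{lem:encode}, putting the tests for presence of vertices in the quantifier-free part. Each instance of that part depends on at most $e$ bits. We obtain a circuit of depth $c+2$ and size $(E(w)m)^{O(e)}$. This contradicts (F2) when $m$ is a sufficiently large fixed power of $eE(w)$. Hence $\br_d(w)\le(eE(w))^{O(1)}$. This bound is finite, and it is elementary in $w$ if the collapse is elementary.

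Suppose that there are at most $\tow(h,q)$ different $q$-types, and let $d=h+3$. All values of height $d$ are realized by trees of size elementary in $w$. If all these trees could be encoded, we would have $\tow(d,w-1)\le\tow(h,(d+1)E(w))$, which fails for large $w$. So $\br_d$ is elementary.
\end{proof}

\begin{lem}\label{lem:hard}
Let $\C$ be hereditary with elementary model checking. If $\FPT\ne\AW$, then $\C$ is shallow. Under the almost-everywhere ETH, it is elementarily shallow.
\end{lem}
\begin{proof}
Let the algorithm run in time $\tow(h,|\phi|)n^{O(1)}$, and put $d=h+4$. We describe a reduction from model checking on a graph with at most $N$ vertices. Let $w\ge2$ be least such that $\tow(d-2,w-1)\ge N$. Assign to the vertices distinct values of height $d-2$, from among the first $N$. Build a tree $R$ whose root has a child for every vertex and every edge, and attach to this child the one or two corresponding values. Then $|R|=N^{O(1)}$. Using equality of values, a sentence $\phi$ about the graph becomes a tree sentence $\psi$ of length $O(w|\phi|)$.

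We have $|\psi^*|\le\max(|\phi|^2,2^{\poly(w)})$. For large $N$, the choice of $w$ gives
\[
\tow(h,2^{\poly(w)})\le\tow(h+2,w-2)<N.
\]
Given the right table, we can thus decide $\phi$ in time $\tow(h,|\phi|^2)N^{O(1)}$, provided that $E(w)|R|<\br_d(w)$. If $\C$ is not shallow, then $\br_d(w)=\infty$ for all large $w$ and one table suffices. So $\FPT=\AW$.

Now suppose that $\C$ is not elementarily shallow. Fix a constant $K$. Following \cite{PW}, split the $n$ variables of a 3-SAT instance into $K$ groups. For each group form a clique on its assignments and one extra vertex. Add a vertex for each clause, adjacent to the assignments that satisfy it. The instance is satisfiable exactly when this graph has a dominating set of size $K$. The graph has at most $N(n)=K2^{\lceil n/K\rceil}+K+8n^3$ vertices. Let $w(n)$ be the width chosen above for $N=N(n)$.

We do not know the right table, so we try all $2^{\poly(w)}$ of them. With each, use the reduction under its time bound to search for a satisfying assignment, fixing one variable at a time. Accept only if an assignment is found and verified. This takes time $O(N(n)^a)$ for a constant $a$ independent of $K$, which is $O(2^{\varepsilon n})$ for large $K$.

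The procedure is correct on all $n$-variable instances whenever $\br_d(w(n))$ exceeds a certain elementary function of $w(n)$. Since $\br_d$ is non-decreasing and not elementary, it exceeds that function at infinitely many $w$. Since $N(n+1)\le8N(n)$, every large $w$ equals $w(n)$ for some $n$. So the procedure is correct for infinitely many $n$, contrary to the almost-everywhere ETH.
\end{proof}

The three lemmas prove our main theorems. They hold for the colored reading of Definition~\ref{def:props} over every finite relational signature. For graph classes and for stable classes they also hold for the uncolored reading.

\begin{thm}\label{thm:rank}
For a hereditary class $\C$, the following are equivalent:
\begin{enumerate}
\item $\C$ has bounded rank;
\item $\C$ is shallow;
\item $\C$ has alternation collapse.
\end{enumerate}
If they fail, then $\C$ does not have elementary model checking, unless $\FPT=\AW$.
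\end{thm}

\begin{thm}\label{thm:elem}
For a hereditary class $\C$, the following are equivalent:
\begin{enumerate}
\item $\C$ has bounded elementary rank;
\item $\C$ is elementarily shallow;
\item $\C$ has elementary collapse;
\item $\C$ has few types.
\end{enumerate}
If they hold, then $\C$ has elementary model checking. If they fail, then it does not, unless the almost-everywhere ETH is false.
\end{thm}

\subsection{Back to Sparse Graphs}

We first close the gap left in \cite{GPSST}, and show that it contains a counterexample to the literal form of Conjecture (A).

\begin{cor}\label{cor:monotone}
Under the almost-everywhere ETH, a subgraph-closed class has elementary model checking if and only if it has bounded elementary tree rank. If $\FPT\ne\AW$, then some subgraph-closed class of bounded rank does not have elementary model checking.
\end{cor}
\begin{proof}
The algorithm is from \cite{GPSST}. Conversely, a transduction of length $O(r)$ recovers a tree from a subdivision with at most $r$ new vertices per edge. So bounded elementary rank implies bounded elementary tree rank, and Theorem~\ref{thm:elem} applies.

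For the second statement, subdivide every edge of every $N$-vertex graph $\log^*N$ times, and take all subgraphs. If two vertices of degree at least three are within distance $r$, then $N$ is bounded in terms of $r$. So the class has bounded tree rank, and by (F1) bounded rank. Given any graph, attach three pendant vertices to every vertex and subdivide. A sentence $\phi$ about the original graph becomes one of length $O(|\phi|\log^*N)$. A tower of fixed height over this length is at most $f(|\phi|)+N$ for a computable $f$. Elementary model checking would thus give $\FPT=\AW$.
\end{proof}

For Conjecture (C) we need covers whose radius depends only on the rank.

\begin{lem}\label{lem:cover}
Suppose that no transduction produces all trees of height $d$ from a graph class. Then there is $m$ such that every graph in the class has a family of balls of radius at most $100^d$ in which every edge lies in some ball and every vertex lies in at most $dm$ balls.
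\end{lem}
\begin{proof}
Put $r_i=100^i$. Let $H_0$ be the vertex set. Let $H_{i+1}$ consist of the vertices within distance $3r_i$ of $m$ vertices of $H_i$ that are pairwise more than $r_i$ apart. A vertex of $H_d$ unfolds into an $m$-ary tree of height $d$, in which leaves that meet at height $i+1$ are at distance between $r_i/2$ and $7r_i$. Distance formulas therefore define the heights of meets, and we can produce the complete $(m-1)$-ary tree as in Lemma~\ref{lem:encode}. Hence, for some $m$, the set $H_d$ is always empty.

For $i<d$, consider the vertices of $H_i$ at distance more than $3r_i$ from $H_{i+1}$. Choose a maximal subset with pairwise distances more than $r_i$, and take the balls of radius $3r_i$ around it. A vertex in $m$ of these balls would lie in $H_{i+1}$, which is impossible. Starting from any $v\in H_0$, move from $H_i$ to $H_{i+1}$ as long as this takes at most $3r_i$ steps. We stop at some level $i$, within distance $r_i$ of a center and within distance $r_i/33$ of $v$. The ball around this center contains $v$ and its neighbors.
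\end{proof}

\begin{thm}\label{thm:sparse}
A graph class has bounded rank if and only if one transduction produces all its members from a class of bounded tree rank.
\end{thm}
\begin{proof}
The backward direction follows from (F1), since transductions compose. For the forward direction we may assume that $\C$ is hereditary. Suppose that no transduction produces all trees of height $d$ from it. By Theorem~\ref{thm:rank} and Lemma~\ref{lem:structure}, each $G\in\C$ has a $(100^d,s)$-decomposition with $s$ and the depth bounded.

We build a rooted hierarchy of \emph{clusters}, starting with $V(G)$. Let $X$ be a cluster with a decomposition of positive depth and first set $S$. Apply Lemma~\ref{lem:flip} and label the vertices by their atomic types in $N$. For distinct vertices that are not adjacent in $N$, adjacency in $G$ is a symmetric function $F_X$ of their labels. Let $G_X$ join the pairs in $X$ whose adjacency differs from $F_X$. As $k=2$, this is a subgraph of $\Gamma_S$. All graphs $G_X$ are produced from $\C$ by one transduction, so Lemma~\ref{lem:cover} applies to them with a common $m$. The resulting balls are the children of $X$, and they have decompositions of smaller depth. A cluster of depth $0$ has no children. We give its vertices distinct labels and let $F_X$ record all adjacencies.

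Let $H$ be the graph on $V(G)$ and the clusters in which each cluster is joined to its parent and to its elements. Color each cluster $X$ with its level and with $F_X$, and label the edge $vX$ with the label of $v$ in $X$. Then $G$ is definable in $H$. The adjacency of $u,v$ is given by $F_X$ for any cluster $X$ that contains both and has no child containing both. Vertices of $G$ have bounded degree in $H$ and the clusters induce an acyclic graph, so the graphs $H$ exclude a biclique.

Let $H_j$ be the part of $H$ with the clusters at most $j$ levels below the root. We claim that $H_j$ is obtained from $G$ by a fixed transduction that may first make boundedly many copies of each vertex. This implies that the graphs $H_j$ have bounded rank. Indeed, copying only multiplies the number of colors in \eqref{eq:types} by a constant, so the counting argument of Lemma~\ref{lem:upper} still applies for large $p$. By (F1), the graphs $H_j$ then have bounded tree rank and bounded star colorings. In a star coloring, each edge is the only edge from one of its endpoints into some color class. Hence edge labels of $H_j$ from a fixed finite set can be stored as vertex colors.

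The claim is clear for $j=0$. For the inductive step, represent each cluster of the next level by a new copy of its center. Boundedly many copies suffice. On each edge $vX$ of $H_j$, store its label, together with the radii and copy numbers of the children of $X$ centered at $v$. Now the graphs $G_X$, the new balls and their parents are all definable. This proves the claim. At the last level it shows that the graphs $H$ have bounded tree rank, and that a transduction produces $G$ from $H$.
\end{proof}

\section{Conclusions}

On hereditary graph classes, the tower in FO model checking has a single cause: short formulas can define very large trees of each fixed height. The same cause accounts for a non-elementary number of types, and its qualitative form accounts for the strictness of the alternation hierarchy. Bounded pathwidth lies on the tractable side because it excludes such trees.

Two questions remain. First, we have not optimized the height of the tower or the exponent of $n$, both of which depend on the class. It would be interesting to combine elementary dependence with linear running time. Second, our classification leaves out uncolored unstable classes of structures other than graphs. Linear orders show that rank is the wrong criterion there, but having few types may still be the right one.

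\end{document}
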